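\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\Sf}{\mathfrak S}
\newcommand{\af}{\mathfrak a}
\newcommand{\cf}{\mathfrak c}
\newcommand{\pf}{\mathfrak p}
\newcommand{\ef}{\mathfrak e}
\newcommand{\Nm}{\mathrm N}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\dd}{\,\mathrm d}

\title{On the greatest prime factor and balanced divisors of quadratic polynomials}
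\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $n^2+1$ has a prime factor larger than $n^{1.818}$ for infinitely many $n$, improving on the exponents $1.312$ of Grimmelt and Merikoski and $1.317$ of Li. The result holds for $an^2+h$ in every large dyadic range $n\in[X,2X]$, uniformly for square-free $h\le X^{2-\eps}$ outside a set of size $(\log X)^{O(1)}$. The main ingredient is a Type II estimate for factorisations of $an^2+h$ in which both large factors carry arbitrary coefficients.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $P^+(m)$ denote the greatest prime factor of $m$. Landau's conjecture predicts that $P^+(n^2+1)>n^2$ infinitely often. Grimmelt and Merikoski \cite{GM} proved that $P^+(an^2+h)>X^{1.312}$ for some $n\in[X,2X]$, uniformly for square-free $h\le X^{1+\eps}$ under a hypothesis on the character $(\frac{-ah}{\cdot})$. Li \cite{Li} refined the sieve to obtain $1.317$. We increase both the exponent and the range of $h$.

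\begin{theorem}\label{thm:main}
Let $a\ge1$ be an integer and let $0<\eps<1$. There is a constant $C_1$ such that for every $X>C_1$ there is a set $\mathcal E(X)$ of at most $(\log X)^{C_1}$ integers with the following property. If $1\le h\le X^{2-\eps}$ is square-free, $\gcd(a,h)=1$, and $h\notin\mathcal E(X)$, then
\[
\#\{n\in[X,2X]:P^+(an^2+h)>n^{1.818}\}\ge X(\log X)^{-4/3}.
\]
Every fixed $h$ lies outside $\mathcal E(X)$ for all sufficiently large $X$.
\end{theorem}

In particular, $P^+(n^2+1)>n^{1.818}$ infinitely often. Exceptions can only come from zeros of $L$-functions very close to the $1$-line. We say that a Hecke character $\xi$ of an imaginary quadratic field has modulus $q\in\Z_{>0}$ and frequency $m\in\Z$ if $\xi((\alpha))=(\alpha/|\alpha|)^m$ for $\alpha\equiv1\pmod q$.

\begin{theorem}\label{thm:zero}
There is a constant $C_0=C_0(\eps)$ such that for $X>X_0(a,\eps)$ the lower bound in Theorem \ref{thm:main} holds for every square-free $1\le h\le X^{2-\eps}$ with $\gcd(a,h)=1$ that satisfies
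\begin{equation}\label{Z}
L(s,\xi)\ne0\quad\text{for}\quad \operatorname{Re}s\ge1-C_0\frac{\log\log X}{\log X},\quad|\operatorname{Im}s|\le X,
\end{equation}
for all Hecke characters $\xi$ of $\Q(\sqrt{-ah})$ of modulus $q\le\log X$ and frequency $|m|\le X^2$.
\end{theorem}

For characters of finite order, \eqref{Z} follows from the work of Liu \cite{Liu}. In contrast to \cite{GM}, we need $a$ to be fixed. We also fall short of the exponent $2-o(1)$. As the exponent approaches $2$, the range of our Type II estimate shrinks to a point, and it says nothing about products of three primes of size about $X^{2/3}$.

\subsection{Type I and Type II estimates}
From now on $h\le X^{2-\eps}$ is positive, square-free, and coprime to $a$. Put $\LL=\log X$, $D=ah$, and $K=\Q(\sqrt{-D})$, and let $d_K$ and $\chi_K$ be the discriminant and the character of $K$. Let $\varrho(k)$ be the number of roots of $a\nu^2+h$ modulo $k$. We call a prime $p$ \emph{split} if $p\nmid2D$ and $\chi_K(p)=1$, so that $\varrho(p^j)=2$. Let $R_z$ be the indicator function of the integers all of whose prime factors are split and at least $z$. For functions supported on products of split primes we define
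\[
\|f\|:=\sum_k|f(k)|\frac{\varrho(k)}k,\qquad\text{so that}\qquad\|f*g\|\le\|f\|\,\|g\|.
\]
Fix a smooth $\Psi\ge0$ supported on $[1,2]$ with integral $1$. Define $\Omega(ax^2+h)=\Psi(x/X)/(2ax)$ for $x>0$, and $\Omega=0$ elsewhere. We compare the sequences
\[
\A(N)=\sum_{an^2+h=N}\Psi\Bigl(\frac nX\Bigr),\qquad\B(N)=\Sf\varrho(N)\Omega(N),\qquad\Sf=e^\gamma\LL\prod_{p<X}\Bigl(1-\frac{\varrho(p)}p\Bigr),
\]
and write $\W=\A-\B$.

We look for primes $r$ with $an^2+h=kr$, where $k\approx X^\kappa$ carries a highly factorable weight. Let $\pi[y_1,y_2]$ be the positive multiple of the indicator function of the split primes in $(y_1,y_2]$ that has norm $1$. Fix $0<\kappa\le1/3$, $0<\eta\le\eps/100$, and an integer $J\ge1$. Let $k_0$ and then the integer $b$ be large absolute constants, chosen in the proof, and set
\[
P_0=\LL^{k_0},\qquad P=X^{\eta/(100b)},\qquad I=\lfloor(b-1)b^{-2}\log\LL\rfloor.
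\]
With $\pi_0=\pi[P_0,2P_0]$ and $\pi_i=\pi[P^{\exp(-bi)},P^{\exp(b-bi)}]$ for $1\le i\le I$, we define
\begin{gather*}
\sigma=\pi_1^{*b}*\dots*\pi_I^{*b},\qquad\pi'=\pi[X^\eta,X^{2\eta}],\qquad\pi''=\pi[X^{\kappa/J},X^{(\kappa+\eta/8)/J}],\\
w=\pi_0*\sigma^{*3}*\pi'*(\pi'')^{*J}.
\end{gather*}
Then $\sigma$ is supported on $[1,X^{\eta/50}]$ and $w$ on $[X^{\kappa+\eta},X^{\kappa+3\eta}]$.

\begin{theorem}[Type I estimate]\label{thm:I}
Let $z=X^\zeta$ with $0<\zeta\le\eta/200$ fixed, and let $X^\eta\le Q\le X^{2\eta}$. Let $|\alpha|,|\beta|\le X^{o(1)}$, where $\alpha$ is supported on $m\le X^{1-\eta/4}$ with $R_{P_0}(m)=1$, and $\beta$ on split primes $q\sim Q$. Then for large $X$, with an absolute implied constant,
\[
\sum_{m,q,r}\alpha(m)\beta(q)R_z(r)\W(mqr)\ll e^{-\eta/(8\zeta)}\frac{\Sf X}{\log z}\|\alpha\|\,\|\beta\|+X^{1-\zeta/2}.
\]
\end{theorem}

\begin{theorem}[Type II estimate]\label{thm:II}
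Assume \eqref{Z} with $C_0$ large in terms of $\eta$. Let $z=X^\zeta$ with $\zeta>0$ fixed. Let $0\le\alpha,\beta\le R_z$, with $\beta$ supported on $[X^{1-\kappa-\eta},X^{1-3\eta}]$. Then, with an implied constant that does not depend on $J$,
\[
\sum_{k,m,n}w(k)\alpha(m)\beta(n)\W(kmn)\ll\bigl(J^{-1/50}+o(1)\bigr)\frac{\Sf X}{\LL}.
\]
\end{theorem}

Up to factors $X^{O(\eta)}$, this covers the whole range $m,n<X$. Theorem \ref{thm:I} follows quickly from \cite{GM}, and Theorem \ref{thm:II} is the new input.

\subsection{Outline of the proof}
The exponents $1.1$ of Hooley \cite{Hoo}, $1.202$ of Deshouillers and Iwaniec \cite{DI}, $1.2182$ of de la Bret\`eche and Drappeau \cite{BD}, $1.279$ of Merikoski \cite{Mer}, and $1.3$ of Pascadi \cite{Pas} rest on Chebyshev's method, as do those of \cite{GM,Li}. There the complementary divisor is a smooth variable, and one needs upper bounds for sums over primes. We restrict the complementary divisor and apply a lower bound sieve.

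Take $a=1$ for this sketch. We distribute the prime factors of $k$ between $m$ and $n$ to reach a nearly balanced sum
\[
\sum_{AC=\ell^2+h}f(A)g(C),\qquad A\asymp XT,\quad C\asymp X/T,
\]
where $T$ is a power of $\LL$. As in Iwaniec's work \cite{Iw}, we apply Cauchy--Schwarz on $C$ and on the root $\ell$ modulo $C$. The quotients $A,A'$ belonging to $\ell$ and $\ell+jC$ satisfy
\[
AA'=B^2+hj^2,\qquad A\equiv B\pmod j.
\]
This classical identity was used for the Liouville function in \cite{Ter}. For fixed $B$ and $j$ we may exchange small primes between $A$ and $A'$ without changing $f(A)f(A')$. There are so many exchanges that $A$ equidistributes modulo $j$, and the congruence can be dropped. The effect is the one behind the theorem of Maier and Tenenbaum \cite{MT}, and we measure it by the Fourier method of Hooley \cite{Hoo2}.

What remains is a variance $v(T)$ of $f$ over narrow sectors that contain about $T$ ideals. When $h$ is large, there may be no split primes below $T$, so the method of Matom\"aki and Radziwi\l\l\ \cite{MR} does not apply directly. However, exchanging primes also changes the ratio $A/A'$, and this gives essentially $v(\sqrt{H_1H_2})^2\le v(H_1)v(H_2)$. After boundedly many steps the sectors contain a large power of $\LL$ ideals. We then use a standard large values argument, as in \cite{MR,JT}.

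The use of small prime factors in binary problems is modelled on Tao's work \cite{Tao}. The idea of combining auxiliary divisors made of small primes with Cauchy--Schwarz, so as to work at a single scale, comes from the recent papers on consecutive integers and shifted primes \cite{OA1,OA2}. The final step is Harman's sieve \cite{Har}, arranged in the manner of Ford and Maynard \cite{FM}. Its numerical part can be checked by hand.

\subsection{Notations}
We write $n\sim N$ for $N<n\le2N$, and $\widehat\phi(\tau)=\int\phi(u)e^{-i\tau u}\dd u$. Unless stated otherwise, implied constants and $o(1)$ terms may depend on the fixed parameters, but never on $h$. All arguments of arithmetic functions are at most $X^3$, so an integer $r$ with $R_{X^\zeta}(r)=1$ has $O(1)$ prime factors. We fix a smooth $\psi\ge0$ supported on $[0,1]$ with integral $1$, and we put
\[
T=\LL^{0.785}.
\]

\section{Technical results}
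We quote four results from the literature. The first is not needed for fixed $h$.

\begin{theorem}[\cite{OA3}]\label{thm:qrh}
No Dirichlet $L$-function vanishes for $\operatorname{Re}s>7/8$.
\end{theorem}

The second is a weakened form of \cite[Theorem 1.5]{GM}, obtained by taking $\theta\le1/4$ there.

\begin{theorem}\label{thm:GM}
Let $N\le M\le X\le MN$ and let $1\le h\le X^2$ be square-free and coprime to $a$. Let $\phi$ be smooth and supported on $[-1,1]$, with $\phi^{(j)}\ll_j1$. If $\alpha,\beta$ are bounded and $\beta$ is supported on square-free integers, then
\[
\sum_{\substack{m\sim M\\n\sim N}}\alpha(m)\beta(n)\Bigl(\sum_{mn\mid a\ell^2+h}\phi\Bigl(\frac\ell X\Bigr)-\frac{\varrho(mn)}{mn}X\widehat\phi(0)\Bigr)\ll X^{o(1)}\bigl(M^{1/2}X^{1/2}+NX^{7/8}h^{1/16}\bigr).
\]
\end{theorem}

The third is the subconvexity bound of Michel and Venkatesh \cite[Theorem 1.1]{MV}, applied to the representation of $\mathrm{GL}_2$ over $\Q$ induced by a Hecke character.

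\begin{theorem}\label{thm:MV}
There is an absolute $\delta_0>0$ such that, for every Hecke character $\xi$ of $K$ of modulus $q$ and frequency $m$,
\[
L(\tfrac12+i\tau,\xi)\ll\bigl(|d_K|q^2(1+|m|+|\tau|)^2\bigr)^{1/4-\delta_0}.
\]
\end{theorem}

The fourth is used only to describe $\mathcal E(X)$.

\begin{theorem}\label{thm:zeros}
\textup{(i) (\cite[Theorem 1.2]{TZ})} The $L$-functions of the unitary cuspidal representations of $\mathrm{GL}_2$ over $\Q$, with central character of finite order and analytic conductor at most $Q$, have in total $O(Q^{O(1-\beta)})$ zeros with $\operatorname{Re}s\ge\beta$ and $|\operatorname{Im}s|\le Q$.

\textup{(ii) (\cite[Theorem 2]{Col}, \cite{Fog})} For fixed $K$ there is $c>0$ such that, for $\xi$ of modulus $q$ and frequency $m$, and $V=|m|+|\operatorname{Im}s|+20$, we have $L(s,\xi)\neq0$ for
\[
\operatorname{Re}s\ge1-c\big/\bigl(q^{1/2}+(\log V)^{2/3}(\log\log V)^{1/3}\bigr).
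\]
\end{theorem}

For a Dirichlet character $\chi$ put $\delta_\chi=1$ if $\chi$ is principal or induced by $\chi_K$, and $\delta_\chi=0$ otherwise. For any fixed $A>0$, any $y\ge\LL^{100}$, and $\chi$ of modulus at most $(\log y)^A$, we have
\begin{equation}\label{pnt}
\sum_{p\le y\text{ split}}2\chi(p)=\delta_\chi\operatorname{li}(y)+O\bigl(y(\log y)^{-A}\bigr).
\end{equation}
For fixed $h$ this is the Siegel--Walfisz theorem. In general Theorem \ref{thm:qrh}, applied to $\chi$ and $\chi\chi_K$, gives the error term $O(y^{7/8}\log^2(Xy))$. It follows that $\Sf=\LL^{o(1)}$ and $L(1,\chi_K)=\LL^{o(1)}$. It also follows that the integers with $R_z(r)=1$, weighted by $\varrho(r)$, obey the usual asymptotic laws for integers without small prime factors. In particular, for $z=X^\zeta$ and $2\le u\ll1$,
\begin{equation}\label{buch}
\prod_{p<z}\Bigl(1-\frac{\varrho(p)}p\Bigr)=\frac{(e^{-\gamma}+o(1))\Sf}{\log z},\qquad\sum_{r\le z^u}R_z(r)\varrho(r)=(\omega(u)+o(1))\frac{z^u}{\log z}.
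\end{equation}
Here Buchstab's function satisfies $\omega(u)\ge1/2$ and $\omega(u)=e^{-\gamma}+O(e^{-u})$.

\begin{lemma}\label{lem:sieve}
Let $z=X^\zeta$ and let $k\le X^{1/2}$ with $R_{P_0}(k)=1$. Then
\[
\sum_rR_z(r)(\A+\B)(kr)\ll_{a,\zeta}\frac{\Sf X}\LL\frac{\varrho(k)}k.
\]
For $0<|t|<P_0$ and $X\le Y\ll XP_0$, the number of $1\le B\le Y$ such that $B^2+Dt^2=kr$ with $R_z(r)=1$ is $\ll Y\LL^{-1+o(1)}\varrho(k)/k$.
\end{lemma}
\begin{proof}
The bound for $\B$ follows from \eqref{buch}. For the other two bounds, apply an upper bound sieve in each of the $\varrho(k)$ root classes modulo $k$, using the primes $p<\min(z,X^{1/10})$ that do not divide $2ak$, respectively $2akt$. Omitting the divisors of $2ak$ costs a factor $O(1)$, and omitting those of $t$ costs $\LL^{o(1)}$.
\end{proof}

\section{Exchanging small prime factors}
For an arithmetic function $f$ write $f_{\chi,\tau}(k)=f(k)\chi(k)k^{i\tau}$. Put $L_\tau=\min(1+|\tau|\LL,\LL)$.

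\begin{lemma}\label{lem:mix}
Let $|\tau|\le\LL$ and let $\chi$ have modulus at most $\LL$. If $b$ is large enough, then
\[
\|\sigma_{1,\tau}*\sigma^{*2}\|\ll L_\tau^{-1.02},\qquad\|\sigma_{\chi,\tau}^{*2}*\sigma^{*2}\|\ll\begin{cases}L_\tau^{-1.8}&\text{if }\delta_\chi=1,\\ \LL^{-1.385}L_\tau^{-0.415}&\text{if }\delta_\chi=0.\end{cases}
\]
\end{lemma}
\begin{proof}
Let $(n,k)=(3b,b)$ or $(4b,2b)$, respectively. By submultiplicativity it suffices to bound the product over $1\le i\le I$ of $N_i=\|(\pi_i)_{\chi,\tau}^{*k}*\pi_i^{*(n-k)}\|\le1$. Put $\lambda=k/(n-k)$, so that $\binom nk\lambda^k\ge(1+\lambda)^n/(n+1)$. The binomial theorem gives
\[
\binom nk\lambda^k(\pi_i)_{\chi,\tau}^{*k}*\pi_i^{*(n-k)}=\frac1{2\pi}\int_0^{2\pi}\bigl(\pi_i+\lambda e^{i\vartheta}(\pi_i)_{\chi,\tau}\bigr)^{*n}e^{-ik\vartheta}\dd\vartheta.
\]
Writing $\mathbb E$ for the average over $p$ with the probabilities $2\pi_i(p)/p$, we deduce
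\begin{equation}\label{block}
N_i\le(n+1)\sup_\vartheta\biggl(\frac{\mathbb E|1+\lambda e^{i\vartheta}\chi(p)p^{i\tau}|}{1+\lambda}\biggr)^n.
\end{equation}
Here $v_i<\log p\le e^bv_i$ with $v_i=e^{-bi}\log P\gg\LL^{1/b}$. By \eqref{pnt}, for each fixed $m\ne0$,
\[
\mathbb E(\chi(p)p^{i\tau})^m=\frac{\delta_{\chi^m}}b\int_{v_i}^{e^bv_i}e^{im\tau v}\frac{\mathrm dv}v+o(1).
\]
Call $i$ good if $|\tau|v_i\ge1$. For good $i$ these moments are at most $2/b+o(1)$ in size. The function $|1+\lambda e^{i\vartheta}|$ has an absolutely convergent Fourier series, so the average in \eqref{block} is within $O(1/b)$ of the mean of this function. That mean is $\sum_j\binom{1/2}j^24^{-j}<1.064$ for $\lambda=1/2$, and $4/\pi$ for $\lambda=1$. Hence for good $i$ we have, with absolute constants,
\[
N_i\ll b(1.064/1.5)^{3b}\le be^{-1.03b}\quad\text{and}\quad N_i\ll b(2/\pi)^{4b}\le be^{-1.806b},
\]
respectively. If $\lambda=1$ and $\delta_\chi=0$, then for every $i$ the average in \eqref{block} is at most $\sqrt2+o(1)$ by Cauchy--Schwarz, so $N_i\ll be^{-1.386b}$. There are at least $(b-1)b^{-2}\log L_\tau-O(1)$ good indices, and the lemma follows on multiplying.
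\end{proof}

We call $f$ \emph{admissible} if $f=\pi_0*\sigma^{*2}*F$, where $F$ is real and $F\ll\LL R_{X^\zeta}$ for some fixed $\zeta>0$. By \eqref{pnt} we have $\pi_i\le(1+O(1/\LL))/b$ for $i\ge1$, and $\pi_0\ll\log P_0$. Stirling's formula then gives
\begin{equation}\label{sup}
\sigma^{*u}\ll\bigl((ub)!\,b^{-ub}\bigr)^I\ll\LL^{u\log u-u+O(b^{-1}\log b)},\qquad u=1,2,3.
\end{equation}
Since $\log4-1<0.3863$, for large $b$ an admissible $f$ satisfies
\begin{equation}\label{adm}
f\ll\LL^{0.387},\qquad\sum_{A\le Y}|f(A)|\varrho(A)\ll Y\quad(Y\ge X^{1/2}).
\end{equation}
The same bounds hold if we omit $\pi_0$, or one copy of $\pi_1$, or both, from the convolution.

\begin{lemma}\label{lem:mean}
For admissible $f$ there is a real number $\langle f\rangle\ll1$, linear in $F$, such that for $X\le Y\le XP_0$ and smooth $V$ with compact support in $(0,\infty)$,
\[
\sum_Af(A)\varrho(A)V(A/Y)=\langle f\rangle Y\widehat V(0)+O(Y\LL^{-1/2}).
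\]
\end{lemma}
\begin{proof}
Write $f=\pi_1*f'$ and $A=pA'$, and let $c$ be the non-zero value of $\pi_1$. We sum over $p$ by \eqref{pnt}. Each dyadic range of $A'$ contributes $O(Y/\LL)$ by \eqref{adm}. Outside $O(\log\LL)$ such ranges, the sum over $p$ is either empty or unaffected by the end points of the support of $\pi_1$. Moreover $\log p=\log(X/A')+O(\log\LL)$. This proves the lemma with
\[
\langle f\rangle=c\sum_{P^{\exp(-b)}<X/A'\le P}\frac{f'(A')\varrho(A')}{A'\log(X/A')}.\qedhere
\]
\end{proof}

For admissible $f$ and integers $B\ge1$, $t\neq0$, we define the sum over balanced divisors
\[
S(B,t)=\sum_{AA'=B^2+Dt^2}f(A)f(A')\psi\Bigl(\log\frac BA\Bigr).
\]
The next proposition says that, for most $B$, these divisors are evenly spread in size and over residue classes.

\begin{proposition}\label{prop:exchange}
Let $f$ be admissible, $0<|t|<P_0$, and $X\le Y\ll XP_0$. Let $\chi$ have modulus at most $\LL$, and let $1/T\le\delta\ll1$. For each $B$, let $U_B$ be a smooth function supported on an interval of length $O(\delta)$ within $O(\log\LL)$ of the origin, with $U_B^{(j)}\ll\delta^{-j}$ for $0\le j\le20$. Then
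\[
\sum_{B\le Y}\Bigl|\sum_{AA'=B^2+Dt^2}f(A)f(A')\chi(A)U_B\Bigl(\log\frac BA\Bigr)-\delta_\chi\widehat{U_B}(0)S(B,t)\Bigr|\ll Y\LL^{-0.8+o(1)}.
\]
Furthermore, $\sum_{B\le Y}|S(B,t)|\ll Y\LL^{o(1)}$.
\end{proposition}
\begin{proof}
Pointwise we have $|f_{\chi,\tau}*f|\ll\LL^2\,\pi_0^{*2}*|\sigma_{\chi,\tau}^{*2}*\sigma^{*2}|*R_{X^\zeta}$. Lemma \ref{lem:sieve} therefore gives
\[
\sum_{B\le Y}|(f_{\chi,\tau}*f)(B^2+Dt^2)|\ll Y\LL^{1+o(1)}\|\sigma_{\chi,\tau}^{*2}*\sigma^{*2}\|.
\]
We apply Fourier inversion to $U_B$ and $\psi$. Uniformly in $B$ we have $\widehat{U_B}(\tau)\ll\delta(1+\delta|\tau|)^{-20}$, so the range $|\tau|>\LL$ is negligible. By Lemma \ref{lem:mix}, the range $1\le|\tau|\le\LL$ contributes $\ll Y\LL^{-0.8+o(1)}$. If $\delta_\chi=0$, then so does $|\tau|\le1$, since $\int_0^1\LL^{-1.385}(\tau\LL)^{-0.415}\dd\tau\ll\LL^{-1.8}$. If $\delta_\chi=1$, then $\chi=1$ on the support of $f$, and for $|\tau|\le1$ we use
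\[
\widehat{U_B}(\tau)-\widehat{U_B}(0)\widehat\psi(\tau)\ll|\tau|\log\LL,\qquad\int_0^1\tau(\tau\LL)^{-1.8}\dd\tau\ll\LL^{-1.8}.
\]
The last assertion follows from $\int_0^1L_\tau^{-1.8}\dd\tau\ll1/\LL$.
\end{proof}

\section{Upper bounds for averaged correlations}
In this section we assume \eqref{Z}, and $f$ is admissible with $\langle f\rangle=0$. Let $1\le q\ll T$ and $\upsilon\in\{1,\chi_K\}$, where $\upsilon=\chi_K$ is allowed only if $d_K\mid q$. For $W$ with compact support in $(0,\infty)\times\R$, put
\[
\CC_{q,\upsilon}(H;W)=\frac1{XH^2}\sum_{\substack{t\ne0\\q\mid t}}\sum_{B\ge1}\upsilon(B)S(B,t)W\Bigl(\frac B{XH},\frac tH\Bigr).
\]

\begin{proposition}\label{prop:corr}
There are absolute constants $k_0\ge100$ and $0<c_0\le1/100$, independent of $b$, such that $\CC_{q,\upsilon}(T;W)\ll\LL^{-c_0}$ for every fixed smooth $W$.
\end{proposition}

We take $k_0=3/2+0.285\cdot2^{i_0}$, where the integer $i_0$ is so large that $k_0\ge\max(100,6/\delta_0)$.

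\subsection{Hecke characters}
The order $\mathcal O=\Z[q\sqrt{-D}]$ contains $2aq\mathcal O_K$. Let $\Xi$ be the set of Hecke characters $\xi$ of modulus $2aq$ that satisfy
\[
\xi((\alpha))=\upsilon(B)(\alpha/|\alpha|)^{m_\xi}\quad\text{for all }\alpha=B+t\sqrt{-D}\in\mathcal O\text{ coprime to }2aq,
\]
where $m_\xi$ is the frequency. For an integral ideal $\mathfrak n$ coprime to $2aq$ and any $m\in\Z$, orthogonality gives
\[
\sum_{\xi\in\Xi,\ m_\xi=m}\xi(\mathfrak n)=\frac{|\operatorname{Pic}\mathcal O|}{|\mathcal O^\times|}\sum_{\alpha\in\mathcal O,\ (\alpha)=\mathfrak n}\upsilon(B)e^{im\arg\alpha},
\]
where $-\pi<\arg\alpha\le\pi$. Let $\phi$ be Lipschitz and compactly supported, with $\widehat\phi(\tau)\ll(1+|\tau|)^{-2}$. Summing a Fourier series, we get
\begin{equation}\label{trace}
c_q\sum_{\xi\in\Xi}\widehat\phi\Bigl(\frac{m_\xi\sqrt D}X\Bigr)\xi(\mathfrak n)=X\sum_{\alpha\in\mathcal O,\ (\alpha)=\mathfrak n}\upsilon(B)\phi\Bigl(\frac{X\arg\alpha}{\sqrt D}\Bigr),
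\end{equation}
where $c_q=|\mathcal O^\times|\sqrt D/(2\pi|\operatorname{Pic}\mathcal O|)=\LL^{o(1)}/q$ by the class number formula. The function $\phi_0(u)=\max(1-|u|,0)^2$ has $\widehat{\phi_0}(\tau)=4(\tau-\sin\tau)/\tau^3\asymp(1+|\tau|)^{-2}$. We put
\[
\nu(\xi)=c_q\widehat{\phi_0}(m_\xi\sqrt D/X)>0.
\]

Call an ideal \emph{primitive} if its norm is a product of split primes and it is not divisible by any rational prime. There are $\varrho(A)$ primitive ideals of each such norm $A$, and they satisfy $\xi(\overline\af)=\overline{\xi(\af)}$ if coprime to $2aq$. We extend an arithmetic function to ideals by $f(\af)=f(\Nm\af)$ for primitive $\af$, and $f(\af)=0$ otherwise.

If $\phi=\phi_0$ and $|\alpha|<X$, then only $t=0$ contributes to \eqref{trace}. A product $\af\cf$ of primitive ideals is generated by a rational integer only if $\cf=\overline\af$. Hence, for coefficients supported on primitive ideals coprime to $2aq$ of norm less than $X$,
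\begin{equation}\label{orth}
\sum_{\xi\in\Xi}\nu(\xi)\Bigl|\sum_\af c(\af)\xi(\af)\Bigr|^2=X\sum_\af|c(\af)|^2.
\end{equation}

Let $V$ be smooth and supported in a fixed compact subset of $(0,\infty)$, with $V^{(j)}\ll1$ for $j\le20$. Define
\[
F_H(\xi)=\frac1{XH}\sum_\af f(\af)V\Bigl(\frac{\Nm\af}{XH}\Bigr)\xi(\af),\qquad v(H)=\sum_{\xi\in\Xi}\nu(\xi)|F_H(\xi)|^2.
\]

\begin{lemma}\label{lem:long}
We have $v(P_0/\LL)\ll\LL^{-1/2}$.
\end{lemma}
\begin{proof}
The trivial character, if it belongs to $\Xi$, contributes $\ll\LL^{-1+o(1)}$ by Lemma \ref{lem:mean}. Write $f=\pi_0*f_1$, and note that the two factors have coprime supports. By Mellin inversion it suffices to bound $\sum_{\xi\ne1}\nu(\xi)|G_0(\xi)G_1(\xi)|^2$, where
\[
G_0(\xi)=\sum_\pf\frac{\pi_0(\pf)\xi(\pf)}{\Nm\pf^{1+i\tau}},\qquad G_1(\xi)=\sum_\af\frac{f_1(\af)\xi(\af)}{\Nm\af^{1+i\tau}}V_1\Bigl(\frac{\Nm\af}{X/\LL}\Bigr),
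\]
and $V_1$ is a fixed smooth cut-off. We have $|G_0|\le1$, and $\sum\nu|G_1|^2\ll\LL^2$ by \eqref{orth} and \eqref{adm}. By the decay of the Mellin transform we may therefore assume that $|\tau|\le\LL$. We may also discard all $\xi$ with $|G_0(\xi)|\le\LL^{-2}$. For $|m_\xi|>\LL^3X/\sqrt D$, the weight $\nu(\xi)$ is $O(\LL^{-6})$ times the weight formed with $\LL^3X$ in place of $X$. By \eqref{orth} for that weight, such characters contribute $O(1/\LL)$.

Let $\mathcal U$ be the set of the remaining non-trivial characters, on which $\LL^{-8}\le\nu\le\LL^{o(1)}$. Let $l$ be the largest integer with $(2P_0)^l<X$. A product of $2l$ split prime ideals is generated by a rational integer only if they form conjugate pairs. Thus \eqref{trace} gives
\[
\sum_\xi\nu(\xi)|G_0(\xi)|^{2l}\le X\Bigl(2l\sum_\pf\frac{\pi_0(\pf)^2}{\Nm\pf^2}\Bigr)^l\le X\Bigl(\frac{O(\LL)}{P_0}\Bigr)^l,
\]
and hence $|\mathcal U|\le X^{5/k_0+o(1)}\le X^{\delta_0}$.

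Let $X^{1-\delta_0}\le N\le X$. For distinct $\xi,\xi'\in\mathcal U$, Theorem \ref{thm:MV} and a contour shift bound a smooth sum of $\xi\overline{\xi'}$ over the ideals of norm $\asymp N$ by $N^{1/2}X^{1/2-2\delta_0+o(1)}\ll NX^{-\delta_0}$. By duality we obtain, for arbitrary coefficients,
\begin{equation}\label{HM}
\sum_{\xi\in\mathcal U}\Bigl|\sum_{\Nm\af\asymp N}c(\af)\xi(\af)\Bigr|^2\ll N\LL\sum_\af|c(\af)|^2.
\end{equation}

Now write $f_1=\pi_1*f_2$. In $G_1$ we replace $f_1(\af)$ by $\sum_{\pf\cf=\af}\pi_1(\pf)f_2(\cf)$. The difference is supported on ideals divisible by a rational prime $p>P^{\exp(-b)}$, so its contribution saves a power of $X$ by \eqref{HM}. We split $\Nm\pf$ into $O(\LL)$ dyadic ranges and separate $\pf$ from $\cf$ by Mellin inversion. By \eqref{HM}, each resulting sum over $\cf$ has sum of squares $O(\LL^2)$ over $\mathcal U$. By \eqref{Z} and the explicit formula, for $\xi\in\mathcal U$ and $P^{\exp(-b)}\le y\le P$ we have
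\[
\sum_{\Nm\pf\le y}\xi(\pf)\log\Nm\pf\ll y\LL^2\bigl(y^{-C_0(\log\LL)/\LL}+\LL^{-100}\bigr)\ll y\LL^{-10},
\]
provided that $C_0$ is large in terms of $\eta$ and $b$. By partial summation each sum over $\pf$ is $O(\LL^{-3})$ when the Mellin variable is $O(\LL)$, and larger values are negligible. Thus $\sum_{\xi\in\mathcal U}|G_1(\xi)|^2\ll\LL^{-2}$.
\end{proof}

\subsection{Shortening the sectors}
Let $\LL^{1/2}\le H',H''\le P_0/\LL$ and $H=\sqrt{H'H''}$. Put $V^\sharp(x)=\int V(xe^u)V(xe^{-u})\dd u$. We claim that
\begin{equation}\label{key}
c_q\sum_{\xi\in\Xi}\widehat\phi\Bigl(\frac{m_\xi\sqrt D}X\Bigr)F_{H'}(\xi)F_{H''}(\xi)=\CC_{q,\upsilon}\bigl(H;V^\sharp(x)\phi(y/x)\bigr)+O(\LL^{-1/10}).
\end{equation}
Indeed, by \eqref{trace} the left-hand side equals
\[
\frac1{XH^2}\sum_{\alpha=B+t\sqrt{-D}\in\mathcal O}\upsilon(B)\phi\Bigl(\frac{X\arg\alpha}{\sqrt D}\Bigr)\sum_{\af\cf=(\alpha)}f(\af)f(\cf)V\Bigl(\frac{\Nm\af}{XH'}\Bigr)V\Bigl(\frac{\Nm\cf}{XH''}\Bigr).
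\]
Here $B\asymp XH$ and $t\ll H$. The terms with $t=0$ have $\cf=\overline\af$ and contribute $O(\LL^{0.387}/H)$ by \eqref{adm}. If $t\ne0$, then $|t|<P_0$, so $(\alpha)$ is primitive whenever its norm is a product of two numbers in the support of $f$. The factorisations of $(\alpha)$ then correspond bijectively to the factorisations $AA'=B^2+Dt^2$.

With $A=Be^{-u}$ we have $A'=Be^u(1+O(X^{-\eps}))$ and $X\arg\alpha/\sqrt D=Xt/B+O(X^{-\eps})$, and these errors are negligible. The weight becomes $V(xe^{u_0-u})V(xe^{u-u_0})$, where $x=B/(XH)$ and $u_0=\log(H/H')\ll\log\LL$. Its integral over $u$ is $V^\sharp(x)$, so Proposition \ref{prop:exchange} gives \eqref{key}.

\begin{proof}[Proof of Proposition \ref{prop:corr}]
First let $V$ be real, so that $F_H(\xi)$ is real, and take $\phi=\phi_0$. By \eqref{key} and the last part of Proposition \ref{prop:exchange}, we have $v(\LL^{1/2})\ll\LL^{o(1)}$. The main term in \eqref{key} depends only on $H$. Comparing the pairs $(H,H)$ and $(H',H'')$ and applying Cauchy--Schwarz, we get
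\[
v(H)\le\sqrt{v(H')v(H'')}+O(\LL^{-1/10}).
\]
Let $H_i=\LL^{1/2+0.285\cdot2^i}$. Then $H_0=T$, $H_{i_0}=P_0/\LL$, and $H_i^2=\LL^{1/2}H_{i+1}$. Therefore
\[
v(H_i)\ll\LL^{o(1)}v(H_{i+1})^{1/2}+\LL^{-1/10}\qquad(0\le i<i_0).
\]
Lemma \ref{lem:long} now gives $v(T)\ll\LL^{-c_0}$ with $c_0=2^{-i_0}/100$. Taking real and imaginary parts, we get the same bound for complex $V$.

Choose $V\ge0$ such that $V^\sharp(x)>0$ on the support of $W$. Mellin inversion of $W(x,xy)/V^\sharp(x)$ in $x$ gives
\[
W(x,y)=\int_\R x^{2i\tau}V^\sharp(x)\phi_\tau(y/x)\dd\tau,
\]
where the $\phi_\tau$ are supported in a fixed interval and decay rapidly in $\tau$, together with all their derivatives. We apply \eqref{key} with $H'=H''=T$ to $\phi_\tau$ and $(1+|\tau|)^{-20}x^{i\tau}V(x)$. Since $|\widehat{\phi_\tau}|\ll(1+|\tau|)^{-50}\widehat{\phi_0}$, the proposition follows from the bound for $v(T)$.
\end{proof}

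\section{A dispersion estimate}
\begin{proposition}\label{prop:disp}
Assume \eqref{Z} and let $f$ be admissible with $\langle f\rangle=0$. Let $\Psi_1\ge0$ be a fixed smooth function with compact support in $(0,\infty)$. Then
\[
\sum_C\Psi_1\Bigl(\frac{CT}X\Bigr)\sum_{\substack{\ell_0\bmod C\\C\mid\ell_0^2+D}}\Bigl|\sum_{\ell\equiv\ell_0\bmod C}f\Bigl(\frac{\ell^2+D}C\Bigr)\Psi\Bigl(\frac\ell{aX}\Bigr)\Bigr|^2\ll XT\LL^{-c_0/2}.
\]
\end{proposition}
\begin{proof}
We open the square and denote the two variables by $\ell$ and $\ell'=\ell+jC$. By \eqref{pnt} and the standard upper bound for non-negative multiplicative functions, there are $\ll\LL^{o(1)}X/T$ pairs $(C,\ell_0)$. By \eqref{adm}, the diagonal $j=0$ thus contributes $\ll X\LL^{0.774+o(1)}\ll XT\LL^{-0.01}$.

For $0<|j|\ll T$ put $A=(\ell^2+D)/C$, $A'=(\ell'^2+D)/C$, and $B=(\ell\ell'+D)/C=A+j\ell$. Then
\begin{equation}\label{forms}
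AA'=B^2+Dj^2,\qquad A\equiv B\pmod j.
\end{equation}
Conversely, suppose that \eqref{forms} holds and $f(A)\ne0$, so that $\gcd(A,j)=1$. With $\ell=(B-A)/j$ we have $j^2(\ell^2+D)=A(A-2B+A')$, and so $A\mid\ell^2+D$. The correspondence is therefore a bijection, with inverse
\[
\ell=\frac{B-A}j,\qquad\ell'=\frac{A'-B}j,\qquad C=\frac{A-2B+A'}{j^2}.
\]

Write $B=XTx$, $j=Ty$, and $\log(B/A)=yv$. Since $A'=Be^{yv}(1+O(X^{-\eps}))$, the product of the three smooth weights equals, up to a negligible error,
\[
W_0(x,y,v)=\Psi_1\Bigl(x\frac{2\cosh(yv)-2}{y^2}\Bigr)\Psi\Bigl(x\frac{1-e^{-yv}}{ay}\Bigr)\Psi\Bigl(x\frac{e^{yv}-1}{ay}\Bigr).
\]
This function is smooth, also at $y=0$. On its support $e^{yv}\in[1/2,2]$ and $xv\asymp xv^2\asymp1$. Hence $x\asymp v\asymp1$ and $y\ll1$. Put $W(x,y)=\int W_0(x,y,v)\dd v$.

We detect the congruence in \eqref{forms} by $\varphi(|j|)^{-1}\sum_{\chi\bmod|j|}\chi(A)\overline\chi(B)$, and apply Proposition \ref{prop:exchange} with $\delta=|y|$. The errors add up to $\ll XT^2\LL^{-0.8+o(1)}\ll XT\LL^{-0.01}$. Since $S(B,j)\ne0$ implies $\gcd(B,j)=1$, the main term is
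\[
\frac1T\sum_{j\ne0}\frac{|j|}{\varphi(|j|)}\sum_B\bigl(1+\one_{d_K\mid j}\chi_K(B)\bigr)S(B,j)W\Bigl(\frac B{XT},\frac jT\Bigr).
\]
By the identity $|j|/\varphi(|j|)=\sum_{d\mid j}\mu^2(d)/\varphi(d)$, this equals
\[
XT\sum_{d\ll T}\frac{\mu^2(d)}{\varphi(d)}\Bigl(\CC_{d,1}(T;W)+\CC_{\operatorname{lcm}(d,|d_K|),\chi_K}(T;W)\Bigr),
\]
where the second correlation is an empty sum unless $\operatorname{lcm}(d,|d_K|)\ll T$. Proposition \ref{prop:corr} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:I}}
Let $E(k)=\sum_{k\mid N}\A(N)-X\varrho(k)/k$. We first show that for $|\alpha'|\le X^{o(1)}$ and $M\le X^{1-\eta/8}$,
\begin{equation}\label{level}
\sum_{m\sim M}\sum_{q\sim Q}\alpha'(m)\beta(q)E(mq)\ll X^{1-\eta/20}.
\end{equation}
If $MQ\le X^{1-\eta/100}$, this follows from Poisson summation. If $MQ\ge2X$, then Theorem \ref{thm:GM} at the scale $2X$ gives the bound $X^{1-\eta/16+o(1)}$. In the range between, we split into $O(1)$ boxes on which $X'<k=mq\le1.1X'$, where $X'$ is the product of the lower end points. Take a smooth $\phi$ supported on $[-0.9,0.9]$ whose integer translates sum to $1$. Replacing $\Psi(n/X)$ by $\phi(n/k)\sum_j\Psi((n+jk)/X)$ does not change $E(k)$. We separate $k$ by Mellin inversion and apply Theorem \ref{thm:GM} at the scale $X'$. This loses a factor $O(X/X')\ll X^{\eta/100}$, and \eqref{level} follows.

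We may assume that $\alpha,\beta\ge0$. Only $O(X/z)$ values of $n$ are divisible by a prime $p\ge z$ with $p\mid h$. In the sum with $\A$ we may therefore replace $R_z(r)$ by the condition that $r$ has no prime factor below $z$. We bound this condition from above and below by the weights of the fundamental lemma \cite[Lemma 6.3]{IK}, of dimension $2$ and level $X^{\eta/8}$. The remainders are covered by \eqref{level}. For $k=mq$ the sieve density at $p$ is $\varrho(kp)/(p\varrho(k))$. This equals $\varrho(p)/p$ unless $p\mid k$, and we have $\sum_{p\mid k}1/p=o(1)$. By \eqref{buch}, the main term for each $k$ is thus
\[
\bigl(e^{-\gamma}+O(e^{-\eta/(8\zeta)})+o(1)\bigr)\frac{\Sf X}{\log z}\frac{\varrho(k)}k.
\]
By \eqref{buch} and partial summation, $\sum_rR_z(r)\B(kr)$ has the same form, as the terms with $\gcd(k,r)>1$ are negligible. \qed

\section{Proof of Theorem \ref{thm:II}}
\subsection{Balancing the factorisation}
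According to the definition of $w$, write $k=p_0Sqq_1\cdots q_J$, where $S$ has the weight $\sigma^{*3}(S)$. Define
\[
\Phi_S(x)=\sum_{ss'=S}\sigma(s)\sigma^{*2}(s')\psi(x+\log s),\qquad x_j=\log\frac{nqq_1\cdots q_jT}X.
\]
The function $\Phi_S$ is supported on $[-\log S,1]$ and has integral $\sigma^{*3}(S)$. The support of $\beta$ ensures that $x_0\le-\log S$ and $x_J\ge1$. Also $x_j-x_{j-1}=\log q_j\le\LL/J$. We compare the integral with a Riemann sum, and bound the modulus of continuity of $\Phi_S$ by Fourier inversion. This gives
\begin{align*}
\Bigl|\sigma^{*3}(S)&-\sum_{j=1}^J\Phi_S(x_j)\log q_j\Bigr|\\
&\ll\Delta(S):=\LL\int_\R|\widehat\psi(\tau)|\min\Bigl(1,\frac{|\tau|\LL}J\Bigr)|(\sigma_{1,\tau}*\sigma^{*2})(S)|\dd\tau.
\end{align*}
The right-hand side depends only on $S$, and $\|\Delta\|\ll J^{-1/50}+\LL^{-1/50}$ by Lemma \ref{lem:mix}. Since $\alpha*\beta\ll R_z$, Lemma \ref{lem:sieve} shows that replacing $\sigma^{*3}(S)$ by the Riemann sum changes the Type II sum by $O(\|\Delta\|\Sf X/\LL)$. None of these implied constants depends on $J$.

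In the $j$-th term put $C=snqq_1\cdots q_j$ and $A=p_0s'mq_{j+1}\cdots q_J$. This term equals $\Sigma(f)/\LL$, where
\begin{gather*}
\Sigma(f)=\sum_{A,C}f(A)g(C)\W(AC),\qquad f=\pi_0*\sigma^{*2}*\bigl(\LL\alpha*(\pi'')^{*(J-j)}\bigr),\\
g(C)=\psi\Bigl(\log\frac{CT}X\Bigr)(\pi'*g_1)(C),\qquad g_1=\sigma*\beta*(\pi'')^{*(j-1)}*(\pi''\log).
\end{gather*}
It remains to show that $\Sigma(f)=o(\Sf X)$ for fixed $J$. The function $f$ is admissible, and $g_1$ satisfies the second bound in \eqref{adm}, so that $\|g\|\ll1$. By \eqref{sup} we have $g\ll\LL^{c_0/4}$ if $b$ is large enough.

\subsection{Balanced sums}
Let $z_0=X^{\zeta_0}$ with $\zeta_0>0$ small, and put $f_0=\pi_0*\sigma^{*2}*(R_{z_0}\log z_0)$. By Lemma \ref{lem:mean} and \eqref{buch} we have $\langle f_0\rangle\ge1/3$. Thus $f=\theta f_0+f^\flat$, where $f^\flat$ is admissible, $\langle f^\flat\rangle=0$, and $\theta$ is bounded independently of $\zeta_0$.

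Consider the part of $\Sigma(f^\flat)$ coming from $\A$. Under $\ell=an$ the equation $an^2+h=AC$ becomes $\ell^2+D=A\cdot aC$, and a class of $n$ modulo $C$ becomes a class of $\ell$ modulo $aC$. We apply Cauchy--Schwarz on $C$ and this class. Since $\sum_Cg(C)^2\varrho(C)\ll\LL^{c_0/4}X/T$, Proposition \ref{prop:disp} gives the bound $O(X\LL^{-c_0/8})$.

In the part coming from $\B$ we may replace $\varrho(AC)$ by $\varrho(A)\varrho(C)$ with a negligible error, because all prime factors of $C$ exceed $\exp(\LL^{1/(2b)})$. Lemma \ref{lem:mean} with $Y=X^2/C$ then gives $O(\Sf X\LL^{-1/2})$. As $\Sf=\LL^{o(1)}$, we conclude that $\Sigma(f^\flat)=o(\Sf X)$.

In $\Sigma(f_0)$ we split $q$ into dyadic ranges $q\sim Q$, restrict $g_1$ to arguments $\asymp X/(TQ)$, and separate the variables in $\psi$ by Fourier inversion. The restricted $g_1$ has norm $O(1)$, and $p_0s'C/q\le X^{1-\eta/4}$. Theorem \ref{thm:I} gives
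\[
\Sigma(f_0)\ll\bigl(e^{-\eta/(8\zeta_0)}+o(1)\bigr)\Sf X,
\]
with an implied constant independent of $\zeta_0$. Since $\zeta_0$ is arbitrary, $\Sigma(f)=o(\Sf X)$. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:zero}}
\subsection{A sieve inequality}
We describe $r=p_1\cdots p_n$ by the tuple $\bx$ of the numbers $x_i=20\log p_i/\log r$, in decreasing order. Relative to the primes, these tuples are distributed according to the measure
\[
\mathrm d\mathfrak m=\frac{20\dd x_2\cdots\mathrm dx_n}{x_1\cdots x_n}\qquad(x_1+\dots+x_n=20,\ n\ge1).
\]
Let $\mathcal X$ be the set of tuples with $x_n\ge2$ and no subsum in $(9,11)$. Then $n\le9$. Call a set $\mathcal I$ of indices \emph{small} if $\sum_{i\in\mathcal I}x_i\le9$, so that exactly one of $\mathcal I$ and its complement is small. Consider the following simplices of decreasing tuples $\by$, where $|\by|$ is the sum of the entries:
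\begin{align*}
\RR_2&=\{(y_1,y_2):y_1\le\tfrac92,\ y_1+2y_2\ge11\},\\
\RR_3&=\{(y_1,y_2,y_3):|\by|\le9,\ y_2+y_3-y_1\ge2\},\\
\RR_3'&=\{(y_1,y_2,y_3):|\by|\le9,\ y_1-y_2\ge2,\ y_3\ge2\},\\
\RR_4&=\{(y_1,\dots,y_4):|\by|\le9,\ y_4\ge2\}.
\end{align*}
Their volumes are $25/48$, $3/16$, $1/36$, and $1/576$. Let $c(\by)$ equal $2,4,2,2$ on them, respectively, and $0$ elsewhere. Put
\[
\ef(\bx)=\sum_{\mathcal I\text{ small}}(-1)^{|\mathcal I|},\qquad\mathfrak g(\bx)=\ef(\bx)-\sum_{\mathcal I}c(\bx_{\mathcal I}).
\]

\begin{lemma}\label{lem:num}
On $\mathcal X$ we have $\mathfrak g=1$ for $n=1$ and $\mathfrak g\le0$ for $n\ge2$. Moreover $\int_{\mathcal X}\mathfrak g\dd\mathfrak m>0.01$.
\end{lemma}
\begin{proof}
The case $n=1$ is clear. For $n\ge2$ we have $\ef=0$ if $x_1\ge11$, and also, by taking complements, if $n$ is even. Otherwise, let $t_j$ be the number of small sets of size $j$. No set of size $5$ is small, and we find
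\[
\ef=-2,\quad6-2t_3,\quad-20+2t_4,\quad70\qquad\text{for}\quad n=3,5,7,9.
\]
For $n=7$ and $n=9$ (where $t_4=126$) we have $\ef\le2t_4$, which is covered by $\RR_4$. For $n=5$ there are four cases.
\begin{itemize}
\item If $t_3=0$, then the three pairs formed from $x_2,x_3,x_4$ lie in $\RR_2$.
\item If $t_3=1$, then $x_1+x_3\le9$ and $2x_1\ge20-x_3-x_4-x_5$. Thus $(x_3,x_4,x_5)\in\RR_3$.
\item If $t_3=2$, then $\{2,4,5\}$ is small and $\{2,3,5\}$ is not. Thus $(x_3,x_4,x_5)\in\RR_3'$.
\item Let $t_3\ge3$. The set $\{1,4,5\}$ is not small, since $x_2+x_3\ge11$ would force $x_1\ge11/2$. Hence $\{2,3,5\}$ is small, and $x_2+x_3\le7$. Then $\{2,3,4\}$ is small as well, so $t_3=4$ and $\ef=-2$.
\end{itemize}
This proves that $\mathfrak g\le0$ for $n\ge2$.

We next bound the integral of the negative part of $\ef$. For $n=3$ it is
\[
\int_2^9\log\frac9{11-x}\frac{\mathrm dx}x=\frac{\pi^2}6-2\operatorname{Li}_2\Bigl(\frac2{11}\Bigr)-\log\frac{11}9\log\frac{99}4<0.620.
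\]
For $n=5$ and $t_3=4$, the point $(x_2,\dots,x_5)$ lies in the simplex whose vertices are $(3,3,3,3)$ and the permutations of $(5,2,2,2)$. The ordered part of this simplex has volume $3/64$, and on it $x_1\cdots x_5\ge360$. This contributes less than $0.006$. For $n=7$ and $t_4=0$ we have $x_4\ge11/4$ and $x_1+x_2+x_3\le9$. Hence $x_3,\dots,x_7\in[2,3]$ and $x_2\in[11/4,25/8]$. The volume is at most $1/320$ and $x_1\cdots x_7\ge457$, so this contributes less than $0.003$. We account for $n=7$ and $t_4\ge1$ by raising the weight of $\RR_4$ from $2$ to $22$ below.

It remains to integrate the terms with $c$. Given $\by$, let $\mathcal Z$ be the set of $u\in[2,18-|\by|]$ such that $u+s\notin(9,11)$ for all subsums $s$ of $\by$, including $s=0$. Let $\lambda(\by)=\int_{\mathcal Z}\mathrm du/u$. If $u_1,\dots,u_k$ complete $\by$ to a point of $\mathcal X$ and $k\ge2$, then all $u_i$ lie in $\mathcal Z$. Inserting $1=\sum_iu_i/(20-|\by|)$ and using symmetry, we bound the integral over all completions by
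\[
\sum_{k\ge1}\frac1{k!}\int\frac{\mathrm du_2\cdots\mathrm du_k}{u_1\cdots u_k}\le\frac1{20-|\by|}\sum_{k\ge1}\frac{\lambda(\by)^{k-1}}{(k-1)!}.
\]
Consequently
\[
\int_{\mathcal X}\sum_{\mathcal I}c(\bx_{\mathcal I})\dd\mathfrak m\le20\int c(\by)\Upsilon(\by)\dd\by,\qquad\Upsilon(\by)=\frac{e^{\lambda(\by)}}{(20-|\by|)\prod y_i}.
\]
We use that the mean of a convex function over a simplex is at most the mean of its values at the vertices.

On $\RR_2$ we have $\mathcal Z=[11-|\by|,9-y_1]\cup[11-y_2,9]$, so
\[
\Upsilon=\frac{9(9-y_1)}{y_1y_2(11-y_2)(11-|\by|)(20-|\by|)}.
\]
This is log-convex, because $(9-y)/y$ is log-convex for $y\le9/2$. At the vertices $(\frac92,\frac92)$, $(\frac{11}3,\frac{11}3)$, $(\frac92,\frac{13}4)$ it is less than $0.01399$, $0.01049$, $0.00898$. Thus $\RR_2$ contributes less than $0.233$.

On $\RR_3$ the set $\mathcal Z$ is contained in
\[
[11-y_3,9]\cup[11-y_2-y_3,9-y_1]\cup[11-|\by|,9-y_1-y_2]\cup[2,9-|\by|]\cup[11,18-|\by|].
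\]
The first three intervals have length at most $y_3-2$ and lie to the right of $8$, $5$, and $2$. They contribute at most $0.825(y_3-2)$ to $\lambda$. With this in place of $\lambda$, the function $\Upsilon$ is log-convex. At the vertices $(2,2,2)$, $(3,3,3)$, $(\frac72,\frac{11}4,\frac{11}4)$, $(\frac72,\frac72,2)$ it is less than $0.00893$, $0.00769$, $0.00638$, $0.00372$. The last two intervals are empty unless $|\by|\le7$, which holds on $1/27$ of $\RR_3$, and there they multiply $e^\lambda$ by at most $18/11$. Thus $\RR_3$ contributes at most
\[
15\Bigl(0.00668+\frac1{27}\cdot\frac7{11}\cdot0.00893\Bigr)<0.104.
\]

On $\RR_3'$ and $\RR_4$ we have $|\by|\ge8$, and $\by$ has three subsums in $[2,7]$ that are at least $2$ apart. So $\mathcal Z\subseteq[2,9]$ has measure at most $1$, and $\Upsilon\le1.5/176$. With the weights $2$ and $22$, these regions contribute less than $0.010$ and $0.007$. The seven bounds add up to $0.983$.
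\end{proof}

\subsection{Proof of Theorem \ref{thm:zero}}
Take $\kappa=0.1819$ and a sufficiently small $\eta\le10^{-6}\eps$. Let $z=X^\zeta$. For a function $G$ put
\[
\A[G]=\frac\LL{\Sf X}\sum_{k,r}w(k)R_z(r)G(r)\A(kr),
\]
and define $\B[G]$ and $\W[G]$ in the same way. In these sums $r$ lies in $\mathcal J=[X^{1.8181-3\eta},X^{1.8181}]$. Integers $r$ that are not square-free are negligible, since they have a divisor $p^2$ with $z\le p\le X^{0.91}$.

Let $\Theta=X^{1-\kappa-\eta/2}$. Write a square-free $d$ as $d_0d_1$, where $d_0$ is the product of its prime factors below $X^{2/11}$. Let $c^+(d_1)$ be the maximum over $u\in\mathcal J$ of $c((20\log p/\log u)_{p\mid d_1})$, and define
\[
G(r)=\sum_{\substack{d\mid r,\ d\le\Theta\\d\text{ square-free}}}\mu(d_0)\bigl(\mu(d_1)-c^+(d_1)\bigr).
\]
Theorem \ref{thm:I} applies with $m=dk/q$, where $q$ is the prime weighted by $\pi'$. Since $\sum_{d\le\Theta}R_z(d)\varrho(d)/d\ll1/\zeta$, it gives
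\begin{equation}\label{useI}
\W[G]\ll\zeta^{-2}e^{-\eta/(8\zeta)}+o(1).
\end{equation}

Let $\mathcal D$ be the set of $r$ with a divisor in $(\Theta,X^{1-4\eta}]$. As a function of the numbers $\log p/\LL$ for $p\mid r$, the product $G\one_{\mathcal D}$ is bounded and locally constant outside finitely many hyperplanes. We cover its support by a grid of cubes of side $\delta$. For small $\delta$, on each cube some fixed subproduct of the primes stays in $[X^{1-\kappa-\eta},X^{1-3\eta}]$. So Theorem \ref{thm:II} applies to each cube. The cubes that meet a hyperplane have total $\B$-mass $O_\zeta(\delta)$, and Theorem \ref{thm:II} transfers this bound to $\A\ge0$. Therefore
\begin{equation}\label{useII}
\W[G\one_{\mathcal D}]=O_\zeta(\delta)+O_{\zeta,\delta}(J^{-1/50})+o(1).
\end{equation}

Now let $r\in\mathcal J$ be square-free with $r\notin\mathcal D$. As $\Theta X^{2/11}<X^{1-4\eta}$, a divisor $d$ of $r$ satisfies $d\le\Theta$ if and only if $d_1\le\Theta$. Summing over $d_0$, we see that $G(r)=0$ unless all prime factors of $r$ are at least $X^{2/11}>r^{1/10}$. Moreover, for every $d\mid r$ exactly one of $d$ and $r/d$ is at most $\Theta<r^{9/20}$. Hence, in the remaining case, the tuple $\bx$ of $r$ lies in $\mathcal X$, and the small sets correspond to the divisors $d\le\Theta$. It follows that $G(r)\le\mathfrak g(\bx)$, with equality outside a set of $\mathfrak m$-measure $O(\eta)$, on which $G=O(1)$.

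By Lemma \ref{lem:num}, the function $G^-=G(1-\one_{\mathcal D})$ thus equals $1$ on primes and is non-positive on the other square-free $r\in\mathcal J$. By \eqref{pnt} and $\|w\|=1+o(1)$, the lemma also gives
\[
\B[G^-]\ge\tfrac12\bigl(0.01-O(\eta)\bigr)+o(1)>0.004.
\]
We choose $\zeta$, then $\delta$, and then $J$ so that \eqref{useI} and \eqref{useII} give $|\W[G^-]|<0.001$ for large $X$. Then
\[
\sum_kw(k)\sum_p\A(kp)\gg\frac{\Sf X}\LL.
\]
Every prime counted here exceeds $(2X)^{1.818}$, and each $n$ is counted for at most one pair $(k,p)$. By \eqref{sup} we have $w\ll\LL^{0.3}$. So there are at least $X\LL^{-1.3-o(1)}$ such $n$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $\mathcal E(X)$ be the set of square-free $h\le X^{2-\eps}$ coprime to $a$ for which \eqref{Z} fails. By Theorem \ref{thm:zeros}(ii), a fixed $h$ is not in this set when $X$ is large.

If $\xi$ factors through the norm, then $L(s,\xi)$ is a product of two Dirichlet $L$-functions up to finitely many Euler factors, and \eqref{Z} holds for it by Theorem \ref{thm:qrh}. Otherwise $\xi$ induces a cuspidal representation of $\mathrm{GL}_2$ over $\Q$ of analytic conductor at most $X^7$. A cuspidal representation is induced from at most three quadratic fields, and distinct $h$ give distinct fields. Theorem \ref{thm:zeros}(i) therefore yields
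\[
|\mathcal E(X)|\ll X^{O(C_0(\log\LL)/\LL)}=\LL^{O(C_0)}.
\]
Theorem \ref{thm:main} now follows from Theorem \ref{thm:zero}. \qed

\end{document}
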